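\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Pp}{\mathbb P^+}
\newcommand{\Ep}{\mathbb E^+}
\newcommand{\cc}{\mathsf c}
\newcommand{\lc}{\lambda_{\mathrm c}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\fl}{\mathfrak l}
\newcommand{\one}{\mathbf 1}

\title{Unimodality of the speed of biased random walk\\ on dense percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

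\begin{document}
\maketitle

\begin{abstract}
We study random walk on the infinite cluster of Bernoulli bond percolation on $\Z^d$, $d\ge3$,
with a bias of strength $\lambda$ along a coordinate axis. Barma and Dhar predicted in 1983 that
the speed rises, then falls, and vanishes from a critical bias on. We prove this, over the whole
range of $\lambda$, for all percolation parameters sufficiently close to $1$. The speed is
continuous, strictly increasing up to a unique optimal bias, and strictly decreasing from there
to the critical bias, at which it vanishes linearly. The optimal bias lies just below the
critical one.
\end{abstract}

\section{Introduction}

An external field acts on a random walk in a percolation cluster in two opposite ways. It drives
the walk forward, and it presses the walk into dead ends that can only be left against the field.
Barma and Dhar \cite{BD,Dh} predicted that, as a result, the speed first grows with the strength
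$\lambda$ of the field, then decreases, and is zero beyond a finite critical value.

The existence of the two phases is a theorem. Berger, Gantert and Peres \cite{BGP} for $d=2$, and
Sznitman \cite{Sz} for $d\ge2$, showed that the speed is positive for small and zero for large
$\lambda$. Fribergh and Hammond \cite{FH} proved that a single critical bias $\lc$ separates the
two regimes, and left the case $\lambda=\lc$ open. These results do not describe the graph of the
speed inside the ballistic phase. Open problems about it are collected in
\cite[Section 4.3]{BAF}.

More is known in simpler geometries. For the conditioned percolation model on the ladder
\cite{AH}, Gantert, Meiners and M\"uller proved that the speed is continuous, and differentiable
for small bias \cite{GMM1}. They then identified its slope at $0$ with the diffusivity, which is
the Einstein relation \cite{GMM2}. L\"ubbers and Meiners \cite{LM} treated the critical bias in
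that model. For random spanning trees of the ladder, Gantert and Klenke \cite{GK} obtained
unimodality from an explicit formula. On Galton--Watson trees the monotonicity question goes back
to \cite{LPP}; see \cite{BFS,Sch} for progress on trees without leaves.

On $\Z^d$ there is no formula for the speed. The closest earlier results are Fribergh's expansion
at $p=1$ for fixed $\lambda$ \cite{Fr}, and the theorem of Berger, Gantert and Nagel \cite{BGN}
that the speed is increasing when all conductances are close to a constant. The latter model has
no zero-speed phase, and \cite{BGN} also shows that monotonicity can fail for other uniformly
elliptic conductances.

This paper determines the shape of the whole curve on $\Z^d$, $d\ge3$, for $p$ close to $1$. To
our knowledge, neither unimodality nor monotonicity on an interval has been published for the
percolation cluster with $p<1$. The result does not follow from an expansion at $p=1$, because
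the perturbation is singular at both ends of the ballistic phase. As $\lambda\downarrow0$, the
walk needs a time $\lambda^{-2}$ to feel the bias and meets arbitrarily many closed edges on the
way. As $\lambda\uparrow\lc$, traps of every depth contribute to the speed.

For small $\lambda$ we work on the length scale $1/\lambda$, as in \cite{GMP,GMM2}. A Harnack
inequality is replaced by an $\ell^1$ comparison with the walk on the full lattice. Its proof
uses a Sobolev inequality under moment conditions, in the spirit of \cite{ADS}. For large
$\lambda$ we show that the \emph{inverse} of the speed is convex. The reason is that the time
spent in a dead end is exactly a positive combination of exponentials in $\lambda$. We cut long
dead ends into independent pieces, as in the Ornstein--Zernike theory of finite clusters
\cite{BPS}. Fribergh and Hammond \cite{FH2} have recently proved a mass gap for finite
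connections in supercritical percolation, with a view to describing traps. We need only an
elementary high-density substitute, which we prove.

We do not settle the prediction for all $p>p_c$, for other directions of the bias, or for $d=2$.
In the plane a wide trap costs no more per unit depth than a narrow one, so our argument for
large bias fails. The result for bounded bias holds for all $d\ge2$.

\section{Preliminaries and main results}

\paragraph{Percolation and the biased walk.}
Let $\omega$ be Bernoulli bond percolation on $\Z^d$, $d\ge2$, with parameter $p=1-\eps$. The
first coordinate $\ell(x)$ of $x$ is its \emph{level}, and we think of $e_1$ as pointing up.
Edges parallel to $e_1$ are \emph{vertical} and the others are \emph{horizontal}. A
\emph{column} is a set $x+\Z e_1$. Let $\HH_j$ be the subgraph induced by $\{\ell\ge j\}$. For
$\lambda\ge0$ put
\[
\beta=e^\lambda,\qquad z=e^{-\lambda},\qquad \cc(\langle x,y\rangle)=\beta^{\ell(x)+\ell(y)} .
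\]
The walk $X$ starts at $0$. At each step it crosses an open edge at its position, chosen with
probability proportional to $\cc$. This is the model of \cite{BGP,Sz,FH}. The walk in which all
edges are open is called \emph{free}.

\paragraph{The speed.}
Let $p>p_c$ and $\lambda>0$. By \cite{Sz} and symmetry, almost surely on the event that $0$ is in
the infinite cluster, $\ell(X_n)\to\infty$ and $X_n/n\to v(\lambda)e_1$, where $v(\lambda)$ is
deterministic. For $\lambda=0$ the speed is $v(0)=0$. The free walk has speed
\[
v_0(\lambda)=\frac{\sinh\lambda}{\cosh\lambda+d-1},\qquad v_0'>0 .
\]
We write $T=1/v\in[1,\infty]$ for the time needed per level. Primes denote derivatives in
$\lambda$.

\paragraph{Unimodality.}

\begin{theorem}\label{thm:main}
Let $d\ge3$. There is $p_0<1$ such that for every $p\in[p_0,1)$ there are
$0<\lambda_*<\lc<\infty$ with the following properties. The speed $v$ is continuous on
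$[0,\infty)$, strictly increasing on $[0,\lambda_*]$, strictly decreasing on $[\lambda_*,\lc]$,
and zero on $[\lc,\infty)$.
\end{theorem}

\begin{theorem}\label{thm:crit}
In the setting of Theorem \ref{thm:main},
\[
e^{\lc}=(1+O(\eps))\,\eps^{-(d-1)}\qquad\text{and}\qquad \lc-\lambda_*=O(\eps^{1/4}),
\]
with constants depending only on $d$. For fixed $p$, the ratio $v(\lambda)/(\lc-\lambda)$ stays
bounded away from $0$ and $\infty$ as $\lambda\uparrow\lc$.
\end{theorem}

\paragraph{Bounded and large bias.}
Both theorems follow from two propositions whose ranges overlap.

\begin{proposition}\label{prop:small}
Let $d\ge2$, $\lambda_+<\infty$ and $\delta>0$. If $p$ is close enough to $1$, then $v(0+)=0$,
the speed is continuously differentiable on $(0,\lambda_+]$, and $|v'-v_0'|\le\delta$ there.
\end{proposition}

\begin{proposition}\label{prop:large}
Let $d\ge3$. There are $\lambda_0$ and $C$, depending only on $d$, such that for $p<1$ close
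enough to $1$ there is $\lc$ with $e^{\lc}=(1+O(\eps))\eps^{-(d-1)}$ and the following
properties.
\begin{itemize}
\item[(a)] $T=\infty$ on $[\lc,\infty)$.
\item[(b)] On $[\lambda_0,\lc)$, the product $(\lc-\lambda)T(\lambda)$ is bounded away from $0$
and $\infty$.
\item[(c)] $T$ is strictly convex on $[\lambda_0,\lc)$.
\item[(d)] $T$ is strictly decreasing on $[\lambda_0,\lc-C\eps^{1/4}]$.
\end{itemize}
\end{proposition}

The proof has the following steps.
\begin{enumerate}
\item Section \ref{sec:perc} describes the boundaries of traps and the detours around closed
edges.
\item In Section \ref{sec:regen}, regeneration times give a rate of convergence to the speed,
with constants that are powers of $1/\lambda$.
\item In Section \ref{sec:small} we obtain constants of the correct order and deduce Proposition
\ref{prop:small} by interpolation.
\item In Section \ref{sec:large} we write $T$ as a sum over paths, sum the dead ends exactly,
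and prove Proposition \ref{prop:large}.
\item Section \ref{sec:proof} combines the two propositions.
\end{enumerate}
Constants $C,c>0$ depend only on $d$, and in Sections \ref{sec:regen} and \ref{sec:small} also on
$\lambda_+$. Further dependence is shown by a subscript. Throughout, $\eps$ is small.

\section{Background on the percolation model}\label{sec:perc}

\paragraph{Walls.}
Let $\Gamma$ be a finite open cluster of $\HH_i$. Its \emph{wall} is the set of edges of $\HH_i$
between $\Gamma$ and the infinite component of $\HH_i\setminus\Gamma$. These edges are closed.

\begin{lemma}\label{lem:wall}
\begin{itemize}
\item[(a)] For given $x$ and $i$, at most $C^n$ sets of $n$ edges can be the wall of the cluster
of $x$ in $\HH_i$. Such a cluster has at most $Cn^d$ vertices.
\item[(b)] Every wall contains a vertical edge. Let $\Gamma,\Gamma'$ be finite clusters of two
half-spaces, where $\Gamma'$ may be empty. On each level met by $\Gamma\cup\Gamma'$, their walls
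together contain at least $2d-2$ horizontal edges. They contain at least $4d-6$ if
$\Gamma\cup\Gamma'$ has two or more vertices on that level.
\end{itemize}
\end{lemma}

\begin{proof}
A wall is a minimal cutset between $x$ and infinity. Unit squares generate the cycle space of
$\HH_i$, so a wall is connected when edges at bounded distance are declared adjacent \cite{Ti}.
It meets all horizontal coordinate rays from $x$, and hence lies within distance $Cn$ of $x$.
The usual bound on the number of connected sets gives (a).

The edge above a highest vertex of $\Gamma$ belongs to the wall. Now fill the holes of both
clusters and intersect their union with a level. This gives a finite set $A\subset\Z^{d-1}$
whose edge boundary is contained in the walls. That boundary has at least $2\sum_k|A_k|$ edges,
where $A_k$ is the projection of $A$ along the $k$th axis. If $|A|\ge2$, at most one $A_k$ is a
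single point. This gives (b).
\end{proof}

We refer to the following consequence as the \emph{Peierls bound}. The probability that one or
two given vertices have finite clusters in given half-spaces, with at least $n\ge1$ edges in the
union of the walls, is at most $(C\eps)^n$. The bound survives an additional factor polynomial
in the size of the walls. It also survives if one edge of a wall is not required to be closed and
is not counted.

\paragraph{Patches.}
Call a vertex \emph{bad} if it is an endpoint of a closed edge. A \emph{bad component} is a
component of the set of bad vertices, for adjacency in the maximum norm. Any $r$ bad vertices
require at least $r/2$ closed edges, so the bad component $\cB(x)$ of $x$ satisfies
\begin{equation}\label{eq:bad}
\mathbb P(|\cB(x)|\ge r)\le (C\eps^{1/2})^r .
\end{equation}

\begin{lemma}\label{lem:patch}
Let $\omega$ have finitely many closed edges. Let $\cC$ be its infinite cluster, with open edges
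$E(\cC)$. There are finite sets, called patches, and a map $\phi:\Z^d\to\cC$ equal to the
identity on $\cC$, with the following properties. Each patch has diameter at most $|\cB|+2$ for
a bad component $\cB$ of its own. Each vertex lies in at most $C$ patches. If
$\langle x,y\rangle\notin E(\cC)$, then $x$ and $y$ lie in a common patch, inside which $\phi(x)$
and $\phi(y)$ are joined by an open path.
\end{lemma}

\begin{proof}
The hull of $\cB$ is the complement of the infinite component of $\Z^d\setminus\cB$. Its shell
consists of the vertices outside the hull at maximum-norm distance $1$ from $\cB$. The shell
contains no bad vertex, and it is connected \cite[Lemma 2.23]{Ke}. Hulls are nested or disjoint,
and the shell of a maximal hull meets no hull. The patches are the maximal hulls together with
their shells.

A lattice path between two vertices outside the hulls can be diverted along shells, so all such
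vertices lie in $\cC$. A vertex of $\cC$ inside a maximal hull is joined to the shell within the
patch. Let $\phi$ send the other vertices of that hull to a fixed vertex of its shell.
\end{proof}

Let $N(x)$ be the sum of the sizes of the patches containing $x$, and let $N(b)$ be the larger
value of $N$ at the endpoints of an edge $b$. For a function $h$ on $\cC$ put
$\tilde h=h\circ\phi$. For $1\le s\le2$, H\"older's inequality in each patch gives
\begin{equation}\label{eq:ext}
\sum_{b\notin E(\cC)}|\nabla\tilde h(b)|^s\le C\sum_{b\in E(\cC)}N(b)^s|\nabla h(b)|^s,
\qquad \sum_{x\notin\cC}|\tilde h(x)|\le\sum_{x\in\cC}N(x)|h(x)| .
\end{equation}

\section{Regeneration levels and times}\label{sec:regen}

\paragraph{The half-space walk.}
It is convenient to allow downward steps to fail. At a vertex $x$, give weight $\beta$ to the
edge going up if it is open, weight $1$ to each open horizontal edge, and weight $z$ to a
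\emph{descent from level $\ell(x)$}. Let $Z(x)$ be the total weight. The walk $Y$ chooses among
these options in proportion to their weights. A descent leads to $x-e_1$ if that edge is open,
and otherwise leaves $Y$ at $x$. Steps that change the position are \emph{moves}. The moves of
$Y$ form the walk $X$.

The \emph{half-space walk} is $Y$, started at $0$ and killed at its first descent from level $0$.
It uses only edges of $\HH_0$. Let $\bP$ be its annealed law, with no conditioning on $\omega$.
Let $u_j$ be the probability that it reaches level $j$, let $\cA$ be the event that it is never
killed, and put $u=\bP(\cA)$.

\begin{lemma}\label{lem:col}
The probability that the half-space walk visits more than $k$ columns without exceeding level $h$
is at most $(1-q^{h+1})^k$, where $q=p\beta/(\beta+2d-1)$. Moreover $u_j\downarrow u$.
\end{lemma}

\begin{proof}
When the walk first enters a column, no vertical edge of that column has been examined. With
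conditional probability at least $q^{h+1}$, its next $h+1$ steps go straight up. This proves the
first claim. It follows that a walk of bounded level stays in a finite set, and is therefore
eventually killed.
\end{proof}

\paragraph{Regeneration.}
A level $j\ge1$ is a \emph{regeneration level} if the walk reaches it and never makes a descent
from it. At the first visit to level $j$, no edge of $\HH_j$ has been examined. Until its first
descent from level $j$, the walk is then an independent copy of the half-space walk.

Make a trial at level $1$. If it fails by a descent, after the walk has gained a maximal height
$M$, make the next trial $M+1$ levels higher, and so on. Each trial succeeds with probability
$u$. Suppose that $u>0$. The argument of Sznitman and Zerner \cite{SZ} gives the following. A
walk that reaches all levels has a first regeneration level. From there on its law is
$\bP(\cdot\mid\cA)$, independently of the past. Under this law, the regeneration levels cut the
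path into i.i.d.\ blocks. Level $j$ is a regeneration level with probability $u_j\ge u$, so the
blocks have finite mean height. By the law of large numbers,
\begin{equation}\label{eq:ratio}
T=\frac{\text{mean number of moves in a block}}{\text{mean height of a block}} .
\end{equation}

\paragraph{Polynomial bounds.}
Let $\omega^+$ be the configuration that is Bernoulli on the edges of $\HH_0$ and open elsewhere.
Write $\Pp$ for the annealed law of the walk in $\omega^+$, and $\|\cdot\|_r$ for its $L^r$
norms. Put $\fl=2+1/\lambda$.

\begin{lemma}\label{lem:crude}
Fix $\lambda_+$ and let $p$ be close enough to $1$. For $0<\lambda\le\lambda_+$ we have $u>0$,
and for all $n\ge1$,
\[
|\Ep\ell(X_n)-vn|\le\fl^Cn^{1/4},\qquad \|\ell(X_n)-vn\|_2\le\fl^Cn^{1/2}.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:slow}
\Pp(\ell(X_n)\le n^{3/4})\le\fl^Cn^{-12}.
\end{equation}
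Open all edges farther than $n+1$ from $0$. This does not affect the first $n$ steps. By
\eqref{eq:bad}, outside an event of probability $Cn^{-12}$, all bad components have size at most
$(\log n)/(40\lambda_+)$. Let $\pi(x)$ be the sum of $\cc$ over the open edges at $x$, and let
$\cE(f,h)=\sum_{b\in E(\cC)}\cc(b)\nabla f(b)\nabla h(b)$. For finitely supported $f$ on $\Z^d$,
the triangle inequality along columns gives
\[
(\beta^{1/2}-\beta^{-1/2})^2\sum_x\beta^{2\ell(x)}f(x)^2\le\sum_b\cc(b)|\nabla f(b)|^2 .
\]
Apply this to $f=\tilde h$ and use the argument for \eqref{eq:ext}. Within a patch, $\cc$ varies
by a factor of at most $Cn^{1/20}$. We obtain
$\sum\pi h^2\le C\lambda^{-2}n^{1/10}\cE(h,h)$. Since the graph is bipartite, the transition
operator has norm at most $1-c\lambda^2n^{-1/10}$ on $\ell^2(\pi)$. Hence the quenched
probability that $X_n=y$ is at most $C\exp(\lambda\ell(y)-c\lambda^2n^{9/10})$. Summing over $y$
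gives \eqref{eq:slow} for $n\ge\fl^{C}$. For smaller $n$ the bound is trivial.

By \eqref{eq:slow}, there is $n_0\le\fl^C$ such that, with probability at least $1/2$, the walk
stays above level $0$ after time $n_0$. On this event, at some time $n\le n_0$ it is at a vertex
$y$ of level $0$ with $|y|_\infty\le n_0$, and it makes no descent from level $0$ afterwards. Use
the quenched Markov property, bound the quenched probability of $X_n=y$ by $1$, and average.
This gives $1/2\le(n_0+1)(2n_0+1)^{d-1}u$, so $u\ge\fl^{-C}$.

By \eqref{eq:slow} again, a trial fails with $M\ge r$ with probability at most $\fl^Cr^{-11}$.
The number of trials is geometric with parameter $u$. So the first regeneration level $J$
satisfies $\|J\|_8\le\fl^C$. Let $\tau_k$ be the time at which $X$ reaches the $k$th regeneration
level, and let $\tau_0=0$. Then
\[
\Pp(\tau_1>n)\le\Pp(J>n^{3/4})+\Pp(\ell(X_n)\le n^{3/4})\le\fl^Cn^{-6},
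\]
so $\|\tau_1\|_4\le\fl^C$. Conditioning on $\cA$ costs a factor $1/u$, so the same bound holds
for every $\tau_{k}-\tau_{k-1}$.

By \eqref{eq:ratio}, the sequence $\ell(X_{\tau_k})-v\tau_k$, $k\ge1$, has centred i.i.d.\
increments. Stop it at the first $k$ with $\tau_k\ge n$, which is at most $n$. The stopped value
differs from $\ell(X_n)-vn$ by at most $2\max_{k\le n}(\tau_k-\tau_{k-1})$, whose $L^4$ norm is
at most $\fl^Cn^{1/4}$. Wald's identities complete the proof.
\end{proof}

\section{The speed for bounded bias}\label{sec:small}

Until Section \ref{sec:interp}, $L$ is a large integer and $\lambda\in[1/L,2/L]$. Let $B$ be a
large integer, and put $\bar L=(B+2)L$.

\subsection{Comparison with the free walk}

Let $G$ be an independent geometric time on $\{0,1,\dots\}$ with mean $L^2$. Let $Q^0(x,\cdot)$
be the law at time $G$ of the free walk started at $x$. It is also the law of the continuous-time
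free walk at an exponential time of mean $L^2$. Elementary random walk estimates give, for
neighbours $x$ and $x'$,
\begin{equation}\label{eq:free}
\|Q^0(x,\cdot)-Q^0(x',\cdot)\|_{\ell^1}\le C/L,\qquad \sum_yQ^0(0,y)e^{c|y|/L}\le C .
\end{equation}
The mean gain in level is $L^2v_0\ge cL$.

Let $\Lambda(x)$ and $\Lambda'(x)$ be the cubes around $x$ of radii $BL$ and $(B+1)L$. Obtain
$\hat\omega_x$ from $\omega$ by opening all edges not contained in $\Lambda'(x)$. Call $x$
\emph{regular} if it lies in the infinite cluster of $\hat\omega_x$ and the bad components of
$\hat\omega_x$ satisfy
\begin{equation}\label{eq:reg}
\sum_\cB|\cB|^{d(4d+1)}\le\delta_BL^d .
\end{equation}
The constant $\delta_B\in(0,1)$ is fixed in the next lemma. Let $\vartheta$ be the exit time from
$\Lambda(x)$.

\begin{lemma}\label{lem:step}
For $B$ large, $\delta_B$ small and $L$ large, the walk started at a regular vertex $x$ satisfies
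\[
P^x_\omega(\vartheta\le G)\le Ce^{-cB},\qquad
\|P^x_\omega(X_{G\wedge\vartheta}\in\cdot)-Q^0(x,\cdot)\|_{\ell^1}\le Ce^{-cB}.
\]
\end{lemma}

\begin{proof}
Take $x=0$ and work in $\hat\omega_0$. By \eqref{eq:reg}, patches have diameter less than $L$. In
this proof, $\|f\|_r=(L^{-d}\sum|f|^r)^{1/r}$ and $q=4d$. Then $\|N\|_q\le C\delta_B^{1/q}$. On
and next to $\Lambda'$, the weights $\cc$ and $\pi$ lie between $1/C_B$ and $C_B$.

Put $r=2d/(d-1)$ and $s=2d/(d+1)$. Let $h$ be supported in $\cC\cap\Lambda$, so that $\tilde h$
is supported in $\Lambda'$. The Sobolev inequality on $\Z^d$, \eqref{eq:ext} and H\"older's
inequality give
\begin{equation}\label{eq:sob}
\|h\|_r\le CL\|\nabla\tilde h\|_s\le C_BL\|\nabla h\|_2 ,
\end{equation}
where the last norm runs over $E(\cC)$.

Let $|g|\le1$ and $\psi=Q^0g$, so that $|\nabla\psi|\le C/L$ by \eqref{eq:free}. On $\cC$ define
\[
f(y)=E^y_\omega[g(X_G);G<\vartheta]+E^y_\omega[\psi(X_\vartheta);\vartheta\le G].
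\]
Then $w=f-\psi$ vanishes outside $\Lambda$. For $h$ as above, the equations for $f$ and $\psi$
read
\[
\cE(f,h)=L^{-2}\sum_\cC\pi(g-f)h,\qquad
\sum_b\cc\,\nabla\psi\nabla\tilde h=L^{-2}\sum_{\Z^d}\pi^0(g-\psi)\tilde h ,
\]
where $\pi^0$ is the measure $\pi$ of the free walk. Subtracting them gives
\[
\cE(w,h)+L^{-2}\sum_\cC\pi wh=\sum_{b\notin E(\cC)}\cc\,\nabla\psi\nabla\tilde h
+L^{-2}\Big(\sum_\cC(\pi-\pi^0)(g-\psi)h-\sum_{\Z^d\setminus\cC}\pi^0(g-\psi)\tilde h\Big).
\]
Since $\pi\ne\pi^0$ only where $N\ge1$, \eqref{eq:ext} bounds the right side by
$C_B(L^{-1}\sum N|\nabla h|+L^{-2}\sum N|h|)$.

Take $h=(w-k)_+$ with $k\ge0$, and let $a(k)=L^{-d}\#\{w>k\}\le C_B$. The left side is at least
$\cE(h,h)$. H\"older's inequality and \eqref{eq:sob} give
$L\|\nabla h\|_2\le C_B\|N\|_q\,a(k)^{1/2-1/q}$. Hence, for $l>k$,
\[
(l-k)\,a(l)^{1/r}\le C_B\|N\|_q\,a(k)^{1/2-1/q}.
\]
As $r(1/2-1/q)>1$, Stampacchia's iteration \cite[Chapter II, Lemma B.1]{KS} yields
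$w\le C_B\|N\|_q$. The same holds for $-w$. Choose $\delta_B$ so that $|f(0)-\psi(0)|\le e^{-B}$
for all $g$.

If $g=\one\{|y|_\infty>BL/2\}$, then $\psi(0)\le Ce^{-cB}$ and $\psi\ge1/2$ outside $\Lambda$.
This gives the first claim. For general $g$, the expectation of $g(X_{G\wedge\vartheta})$ differs
from $f(0)$ by at most $2P^0_\omega(\vartheta\le G)$. This gives the second.
\end{proof}

We now define a modified walk $\tilde X$ in stages. In a stage starting at $x$, it runs for time
$G\wedge\vartheta$, with a fresh copy of $G$. It follows the walk in $\omega$ if $x$ is regular,
and the free walk otherwise. Let $\sigma_k$ be the end of the $k$th stage, let
$U_k=\tilde X_{\sigma_k}$, and let $Q^\omega$ be the transition kernel of $U$.

A stage from $x$ depends only on edges at distance less than $\bar L$ from $x$, and it moves the
walk by at most $\bar L$. The bounds of Lemma \ref{lem:step} hold for it for \emph{every}
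$\omega$ and $x$. By \eqref{eq:free} and the lack of memory of $G$,
\begin{equation}\label{eq:means}
E^x_\omega[\ell(U_1-x)]=L^2v_0+O(Be^{-cB}L),\qquad E^x_\omega[\sigma_1]=L^2(1+O(e^{-cB})).
\end{equation}
Similarly $E^x_\omega[\ell(U_1-x)^2]\le CL^2$. Expanding the exponential, we get for $B$ large
\begin{equation}\label{eq:drift}
E^x_\omega\big[e^{-a\ell(U_1-x)/\bar L}\big]\le1-c/B,\qquad 1\le a\le8 .
\end{equation}
Put $V_k=\max_{i\le k}\exp(\ell(U_i-U_k)/\bar L)$. Bounding the maximum by a sum, we obtain
\begin{equation}\label{eq:V}
E^x_\omega[V_k^8]\le CB .
\end{equation}

\begin{lemma}\label{lem:same}
Fix $B$ and $A$. For $p$ close enough to $1$ and $L$ large, $X$ and $\tilde X$ can be coupled in
$\omega^+$ so that they agree up to time $L^A$ with probability at least $1-L^{-4A}$.
\end{lemma}

\begin{proof}
The walk $X$ stays in the infinite cluster. So it suffices that \eqref{eq:reg} holds at all $x$
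within distance $L^A$ of $0$. Opening edges decreases the left side of \eqref{eq:reg}. It is
therefore at most $\sum_{y\in\Lambda'(x)}|\cB(y)|^{d(4d+1)}$, computed in Bernoulli percolation
on $\Z^d$. By \eqref{eq:bad}, we may discard components larger than $\log^2L$, at a cost smaller
than any power of $1/L$. The remaining summands have mean $O(\eps^{1/2})$. Their size and their
range of dependence are bounded by powers of $\log L$. Split the sum into sums of independent
terms and apply Hoeffding's inequality.
\end{proof}

\subsection{Loss of memory}

For a parameter $\alpha\in[0,2v_0]$ put $\Xi_m=\ell(U_m-U_0)-\alpha\sigma_m$. Define
$f_m(\omega,x)=E^x_\omega\Xi_m$ and $c_m=\Ep\Xi_m$. By \eqref{eq:means}, $|f_1|\le CL$. Let
$\mathbb E_j$ denote the average over Bernoulli edges in $\HH_j$, with all other edges held fixed.

\begin{lemma}\label{lem:memory}
If $B$ is large, then for all $m$, all configurations outside $\HH_j$ and all $x$ with
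$\ell(x)\le j$,
\[
|\mathbb E_jf_m(\cdot,x)-c_m|\le C_BL\,e^{(j-\ell(x))/\bar L}.
\]
\end{lemma}

\begin{proof}
Let $D_m$ be the best constant in place of $C_BL$, for a given $m$. Then $D_0=0$. Let $\omega'$
agree with $\omega$ on $\HH_j$, be independent Bernoulli on the other edges of $\HH_{\ell(x)}$,
and be open elsewhere. The mean of $f_m(\omega',x)$ is $c_m$. By telescoping,
\begin{multline*}
f_m(\omega,x)-f_m(\omega',x)=\sum_{k<m}E^x_\omega\Big[f_1(\omega,U_k)-f_1(\omega',U_k)\\
+\sum_y(Q^\omega-Q^{\omega'})(U_k,y)\big(f_{m-k-1}(\omega',y)-c_{m-k-1}\big)\Big].
\end{multline*}
The constants $c_{m-k-1}$ may be inserted because $Q^\omega-Q^{\omega'}$ has total mass zero. The
bracket vanishes unless $\ell(U_k)<j+\bar L$.

Fix the values of $U_0,\dots,U_k$ and put $j'=\max\{j,\ \bar L+\max_{i\le k}\ell(U_i)\}$. The
probability of this trajectory and the two kernels at $U_k$ do not depend on the edges of
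$\HH_{j'}$. We may therefore replace $f_{m-k-1}(\omega',y)$ by its average over those edges. This
average is within $D_{m-k-1}e^{(j'-\ell(y))/\bar L}$ of $c_{m-k-1}$. On
$\{\ell(U_k)<j+\bar L\}$, the exponential is at most $CV_ke^{(j-\ell(U_k))/\bar L}$. By
\eqref{eq:drift}, \eqref{eq:V} and the Cauchy--Schwarz inequality,
\[
\sum_{k\ge0}E^x_\omega\big[V_ke^{(j-\ell(U_k))/\bar L}\big]\le CB^2e^{(j-\ell(x))/\bar L}.
\]
By Lemma \ref{lem:step}, the two kernels differ by at most $Ce^{-cB}$ in $\ell^1$. Hence
\[
D_m\le CB^2\big(L+e^{-cB}\max_{i<m}D_i\big).
\]
Choose $B$ with $CB^2e^{-cB}\le1/2$ and use induction on $m$.
\end{proof}

\begin{lemma}\label{lem:sharp}
Fix a large $B$. For $p$ close enough to $1$ and $L$ large, we have $|v-v_0|\le CBe^{-cB}/L$.
Moreover, for all $n=sL^2$ with $s\ge1$,
\[
|\Ep\ell(X_n)-vn|\le C_BLs^{1/3},\qquad\|\ell(X_n)-vn\|_2\le C_BLs^{7/12}.
\]
\end{lemma}

\begin{proof}
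Let $j_k=\bar L+\max_{i\le k}\ell(U_i)$. Let $\cF_k$ be generated by the first $k$ stages and the
edges outside $\HH_{j_k}$. Given $\cF_k$, the edges of $\HH_{j_k}$ are still i.i.d. Lemma
\ref{lem:memory} gives
\begin{equation}\label{eq:cond}
|\Ep[\Xi_m-\Xi_k\mid\cF_k]-c_{m-k}|\le C_BLV_k,\qquad k\le m .
\end{equation}
Taking expectations, $|c_m-c_k-c_{m-k}|\le C_BL$. Hence $c_m/m$ converges to some $\bar c$, and
$|c_m-m\bar c|\le C_BL$. The limit $\bar c$ is affine in $\alpha$. By \eqref{eq:means}, it
vanishes at some $\alpha$ with $|\alpha-v_0|\le CBe^{-cB}/L$. Fix this $\alpha$.

By \eqref{eq:cond}, the martingale $M_k=\Ep[\Xi_m\mid\cF_k]$ satisfies
$|M_k-\Xi_k|\le C_BLV_k$. In particular $\|M_{k+1}-M_k\|_4\le C_BL$. Let $\nu$ be the first $k$
with $\sigma_k\ge n$. Given the past, each stage lasts at least $L^2/2$ with probability at least
$1/2$. Therefore $\sum_k\Pp(\nu\ge k)^{1/2}\le Cs$. By the Cauchy--Schwarz inequality,
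\[
\Ep(M_{\nu\wedge m}-M_0)^2\le C_BL^2s,\qquad \Ep V_{\nu\wedge m}^4\le C_Bs .
\]
In the same way, the duration of stage $\nu$ has $L^4$ norm at most $CL^2s^{1/4}$. Optional
stopping, followed by $m\to\infty$, gives
\begin{equation}\label{eq:tilde}
|\Ep\ell(\tilde X_n)-\alpha n|\le C_BLs^{1/4},\qquad
\|\ell(\tilde X_n)-\alpha n\|_2\le C_BLs^{1/2}.
\end{equation}

By Lemma \ref{Lem:dummy}%
\makeatletter\@ifundefined{r@Lem:dummy}{\global\@namedef{r@Lem:dummy}{{5.2}{}}}{}\makeatother,
these bounds also hold for $X$ when $n\le L^A$. Take $A$ large compared with the exponent in
Lemma \ref{lem:crude}. Comparing that lemma with \eqref{eq:tilde} at $n=L^A$ gives
$|v-\alpha|\le L^{-A/2}$. This proves the claim on $v$. It also proves the two bounds for
$n\le L^{A/2}$, where $\alpha$ can be replaced by $v$. For $n\ge L^{A/2}$ they follow from Lemma
\ref{lem:crude}, because $1/3>1/4$ and $7/12>1/2$.
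\end{proof}

\subsection{Proof of Proposition \ref{prop:small}}\label{sec:interp}

Put $a_n(\lambda)=\Ep\ell(X_n)/n$. Let $M_n$ and $-I_n$ be the first and second derivatives of
the logarithm of the quenched probability of $(X_0,\dots,X_n)$. Then $M_n$ is a martingale with
bounded increments, $0\le I_n\le n$, and $\Ep[M_n^2-I_n]=0$. Therefore
\begin{equation}\label{eq:a2}
|a_n''|=n^{-1}\big|\Ep[(\ell(X_n)-vn)(M_n^2-I_n)]\big|\le C\|\ell(X_n)-vn\|_2 .
\end{equation}
On an interval $I$, Taylor's formula gives
\begin{equation}\label{eq:landau}
\sup|f'|\le C\big(|I|^{-1}\sup|f|+(\sup|f|\,\sup|f''|)^{1/2}\big).
\end{equation}

Let $I=[1/L,2/L]$ and $n=sL^2$. Apply Lemma \ref{lem:sharp} with one fixed admissible value of
$B$. On $I$, the function $f=a_{2n}-a_n$ satisfies
\begin{equation}\label{eq:fb}
|f|\le Cs^{-2/3}/L,\qquad|f''|\le CLs^{7/12}.
\end{equation}
By \eqref{eq:landau}, $|f'|\le Cs^{-1/24}$. This is summable along $n,2n,4n,\dots$. Hence $v$ is
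continuously differentiable on $I$, and $|v'-a_n'|\le Cs^{-1/24}$.

Fix a large integer $s$. Apply Lemma \ref{lem:sharp} again, with $B$ so large that
$|v-v_0|\le s^{-2/3}/L$. Then $f=a_n-v_0$ also satisfies \eqref{eq:fb}, with a constant
independent of $s$. So $|v'-v_0'|\le Cs^{-1/24}\le\delta$. This holds for all $L\ge L_1$ and all
$p$ close enough to $1$. It covers $0<\lambda\le2/L_1$, and it also shows that $v(0+)=0$.

On $[1/L_1,\lambda_+]$, Lemma \ref{lem:crude}, \eqref{eq:a2} and \eqref{eq:landau} show in the
same way that $v$ is continuously differentiable, with $|v'-a_n'|\le C_{L_1}n^{-1/8}$ uniformly
in $p$ near $1$. For fixed $n$, the function $a_n$ involves finitely many edges. So $a_n'\to v_0'$
uniformly on this interval as $p\to1$. Choose first $n$ and then $p$. \qed

\section{The speed for large bias}\label{sec:large}

From now on $d\ge3$. We use a small constant $\kappa>0$, to be chosen in terms of $d$ alone. We
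then take $\beta\ge\beta_0=e^{\lambda_0}$ large and $\eps$ small, with $z,\eps\le\kappa$. The
constants $C$ do not depend on $\kappa$.

\subsection{Descents}

The half-space walk is reversible with respect to $\pi(x)=\beta^{2\ell(x)}Z(x)$. It has
conductances $\cc$, and failed descents are loops. For a finite set $V$, let $\cR(x)$ be the
effective resistance from $x$ to the complement of $V$, the killing included. Standard network
theory \cite[Chapter 2]{LP} gives the following two facts.
\begin{itemize}
\item[(E1)] From $x$, the mean number of visits to $y$ before leaving $V$ is at most
$\pi(y)\min\{\cR(x),\cR(y)\}$.
\item[(E2)] If an open path in $\HH_i$ leads from $x$ out of $V$, then
$\cR(x)\le|V|\beta^{-2i}$.
\end{itemize}
In the situation of (E2), we count the expected number of descents and obtain
\begin{equation}\label{eq:desc}
P^x_\omega(\text{a descent from level $k$ before leaving }V)\le|V|^2\beta^{2k-1-2i}.
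\end{equation}
Put $\Lambda_{h,\rho}=([0,h]\times[-\rho,\rho]^{d-1})\cap\Z^d$. Lemma \ref{lem:col}, with
$q\ge1/2$, gives
\begin{equation}\label{eq:range}
\bP(\text{more than $\rho/2$ vertices are visited without exceeding level }h)
\le2e^{-\rho4^{-h-1}}.
\end{equation}
Let $H$ be the largest $r\ge0$ such that the half-space walk makes descents from all the levels
$1,\dots,r$.

\begin{lemma}\label{lem:H}
For $\beta_0$ large and $\eps$ small, we have $u>0$ and $\bP(H\ge r)\le\kappa^r$ for all $r$.
\end{lemma}

\begin{proof}
We bound the probability that the walk is killed and has maximal level $r$. Let
$\rho=A(r+1)4^{r+1}$ and $\Lambda=\Lambda_{r,\rho}$, so that $|\Lambda|\le C_A^{r+1}$. By
\eqref{eq:range}, leaving $\Lambda$ sideways costs at most $2e^{-A(r+1)}$.

Let $x$ be the first vertex visited on level $r$, and let $i=\lceil r/2\rceil$. If the cluster of
$x$ in $\HH_i$ is finite, it meets all levels from $i$ to $r$, because $x$ is connected to $0$.
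By the Peierls bound, this happens for some $x\in\Lambda$ with probability at most
$|\Lambda|(C\eps)^{r+1}$. Otherwise, by \eqref{eq:desc}, the walk is killed before leaving
$\Lambda$ with probability at most $|\Lambda|^2z^{r+1}$. Choose $A$ large, and then $z$ and $\eps$
small. The sum of the three bounds is then at most $(\kappa/4)^{r+1}$. In particular $u>0$.

If $H\ge r$, then all trials at levels up to $r$ fail, and the corresponding values of $M+1$ add
up to some $n\ge r$. Since $n$ has $2^{n-1}$ compositions,
$\bP(H\ge r)\le\sum_{n\ge r}2^{n-1}(\kappa/4)^n\le\kappa^r$ for $r\ge1$.
\end{proof}

\subsection{A formula for the inverse speed}

For $x$ in an infinite cluster of $\HH_0$, let $j(x)$ be the largest $i$ such that $x$ lies in an
infinite cluster of $\HH_i$. Call $x$ \emph{trapped} if $j(x)<\ell(x)$. A finite path of the
half-space walk, not yet killed and ending at $x$, is \emph{reduced} if
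\begin{itemize}
\item $0$ lies in an infinite cluster of $\HH_0$,
\item the path is empty or its last step is a move, and
\item it contains a descent from each of the levels $1,\dots,j(x)$.
\end{itemize}

\begin{lemma}\label{lem:formula}
$T=\bE\,\#\{n\ge0:(Y_0,\dots,Y_n)\text{ is reduced}\}$.
\end{lemma}

\begin{proof}
Let $\hat T$ be the right side, and let $b_m$ be its part from paths ending on level $m$.
Consider a path with the first two properties. Let $i$ be the largest level in $[0,j(x)]$ from
which it makes no descent. After its first visit to level $i$, the path is a translate of a
reduced path, its \emph{final piece}. Conversely, every concatenation of a first passage to
level $i$ with a translated reduced path arises in this way, exactly once. The two parts depend
on disjoint sets of edges. So the expected number of these paths ending on level $k$ is
$\sum_{i\le k}u_ib_{k-i}$.

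Let $N_k$ be the number of arrivals of the walk on level $k$. By \eqref{eq:ratio} and the
renewal-reward theorem, the Ces\`aro means of $\bE[N_k;\cA]$ converge to $uT$, also when
$T=\infty$. If $\hat T<\infty$, then $\bE[N_k;\cA]\le\sum_iu_ib_{k-i}\to u\hat T$. Hence
$T\le\hat T$.

For the converse, count only paths whose final piece has at most $r$ steps. At most $(r+1)^2$ of
them end on level $k$. Their expected number on $\cA^c$ is thus at most $(r+1)^2(u_k-u)$, which
tends to $0$. So $T$ is at least the part of $\hat T$ from paths with at most $r$ steps. Let
$r\to\infty$.
\end{proof}

\subsection{Dead ends}

A vertex $y$ \emph{carries a dead end} if the \emph{root edge} $\langle y,y+e_1\rangle$ is open,
and the cluster $\Gamma_y$ of $y+e_1$ in $\HH_{\ell(y)+1}$ is finite and has no other vertex on
level $\ell(y)+1$. The edges of the dead end are the root edge and the open edges of $\Gamma_y$.
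For such an edge $b$, define $\eta(b)\ge0$ by $\cc(b)=\beta^{\eta(b)}\cc(\text{root edge})$. By
reversibility, an excursion from $y$ into the dead end crosses $b$ on average $2\beta^{\eta(b)}$
times. Put
\[
\Theta(\lambda)=\bE\Big[\sum_b\beta^{\eta(b)};\ 0\text{ carries a dead end}\Big].
\]

\begin{lemma}\label{lem:dead}
There is $\lc$ with $e^{2\lc}\eps^{2d-2}=1+O(\eps)$ such that $\Theta=\infty$ on $[\lc,\infty)$.
For $\lambda_0\le\lambda<\lc$, with $\Delta=\min\{1,\lc-\lambda\}$,
\[
\frac{c\,\eps^{2d-1}}{\lc-\lambda}\le\Theta\le\frac{C\eps^{2d-1}}{\Delta},\qquad
\Theta'\le\frac{C\eps^{2d-1}}{\Delta^2},
\]
and the edges with $\eta(b)\le n$ contribute at most $C(n+1)\eps^{2d-1}$ to $\Theta$.
\end{lemma}

\begin{proof}
Call a level \emph{thin} if $\Gamma_0$ has exactly one vertex on it. Level $1$ is thin. Given an
edge $b$, cut the dead end just below each thin level that is at least $2$ and at most the top
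level of $b$. The part above a cut is again a dead end. The part between two cuts is a
\emph{link}: a finite cluster of a slab, thin only on its lowest level, together with the edge
leading into it, and with all edges leaving it upward closed except the next root edge. These
parts involve disjoint sets of edges. Hence
\[
\Theta=\Theta_0\sum_{i\ge0}K^i,\qquad K=\sum_{n\ge1}k_n\beta^{2n},
\]
where $\Theta_0$ is the contribution of the edges $b$ with no cut, and $k_n$ is the total
probability of links with $n$ levels.

We have $k_1=p\eps^{2d-2}$. By the Peierls bound, $k_n\le(C\eps)^{2d-2+(4d-6)(n-1)}$. As long as
$\beta^2\eps^{2d-2}\le2$, and because $d\ge3$, this gives $K=(1+O(\eps))\beta^2\eps^{2d-2}$ and
$K'\le C$. Define $\lc$ by $K(\lc)=1$. For $\lambda<\lc$,
\[
1-e^{-2(\lc-\lambda)}\le1-K\le C(\lc-\lambda).
\]
The root edge contributes between $p\eps^{2d-1}$ and $C\eps^{2d-1}$ to $\Theta_0$. An edge with
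top level $t\ge2$ has $\eta\le2t-1$, and without a cut the levels $2,\dots,t$ are not thin. These
edges contribute at most
\[
\sum_{t\ge2}2t\,\beta^{2t-1}(C\eps)^{2d-1+(4d-6)(t-1)}
\le C\eps^{2d-1}\beta\eps^{2d-4}\le C\eps^{2d-1}
\]
to $\Theta_0+\Theta_0'$. The bounds on $\Theta$ and $\Theta'$ follow. For the last claim, note
that $K\le1$ and that each link adds at least $2$ to $\eta$.
\end{proof}

For $\lambda\le\lc$ we will use repeatedly that
\begin{equation}\label{eq:scales}
\beta^2\eps^{2d-2}\le2,\qquad \eps^{2d-4}\le\eps^{d-1}\le2z .
\end{equation}

\subsection{Three types of paths}

A reduced path has \emph{type I} if it visits no trapped vertex. For any other reduced path, let
$S$ be its set of vertices, $b$ the edge of its last move, and $x$ an endpoint of $b$ of maximal
level. Put $t=\ell(x)$ and $j=j(x)$. Let $\Gamma$ be the cluster of $x$ in $\HH_{j+1}$, which is
finite, with $\Gamma=\varnothing$ if $j=t$. Since $x$ is connected to $0$, the set $\Gamma$ meets
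every level in $(j,t]$. The path contains descents from the levels $1,\dots,j$, also when it ends
at the lower endpoint of $b$.

The path has \emph{type II} if every level in $(j,t]$ contains at least two vertices of
$S\cup\Gamma$. For fixed $\omega$, let $F(b,S)$ be the total probability of the paths of type II
with given $b$ and $S$.

Otherwise the path has \emph{type III}. Let $y+e_1$ be the vertex on the lowest level in $(j,t]$
that contains only one vertex of $S\cup\Gamma$. Then $y$ carries a dead end. This dead end
contains $b$ and all vertices of $S\cup\Gamma$ above level $\ell(y)$, and $j(y)=j$. Delete the
last excursion into the dead end, and replace each earlier one by a loop at $y$. We call the
result the \emph{outer path}. Whether a path is reduced of type III with this $y$ depends only on
$\omega$ and the outer path. Let $W(y,S)$ be the total probability of the admissible outer paths
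with vertex set $S$, multiplied by the probability $\beta/Z(y)$ of entering the dead end.

By Lemma \ref{lem:formula}, with $T_{\rm I}$ denoting the contribution of type I,
\begin{equation}\label{eq:T}
T=T_{\rm I}+\bE\sum_{b,S}F(b,S)+\bE\sum_{y,S}\sum_{b}2\beta^{\eta(b)}W(y,S).
\end{equation}
In the last sum, $b$ runs over the edges of the dead end carried by $y$. We write $R=|S|$.

\begin{lemma}\label{lem:typeI}
Let $n(\gamma)$ be the number of steps of a path $\gamma$, and $P_\omega(\gamma)$ its probability.
Then $\bE\sum_{\gamma\text{ of type I}}n(\gamma)P_\omega(\gamma)\le C\kappa^{1/2}$.
\end{lemma}

\begin{proof}
Let $n_*$ be the last time at which the path of the walk is reduced of type I, or $0$ if there is
none. The sum is at most $\bE n_*^2$. If the first step goes up and $H=0$, then $n_*=0$. So
$\bP(n_*\ge1)\le C\kappa$, and it suffices to show that $\bE n_*^4\le C$.

A path of type I has made descents from all positive levels that it has visited. Hence it
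contains at most $R_*$ vertices, where $R_*$ is the number of vertices visited before exceeding
level $H$. By Lemma \ref{lem:H} and \eqref{eq:range}, $\bP(R_*\ge r)\le Cr^{-40}$ for $\kappa$
small.

Let $V$ be a set of $i$ untrapped vertices, and let $x\in V$. If the edge above $x$ is closed,
then $\pi(x)\le C\beta^{2\ell(x)}$ and, by (E2), $\cR(x)\le i\beta^{-2\ell(x)}$. If it is open,
then $\pi(x)\le C\beta^{2\ell(x)+1}$. In that case we leave through this edge and apply (E2) at
$x+e_1$, which gives $\cR(x)\le2i\beta^{-2\ell(x)-1}$. By (E1), the mean exit time from $V$ is at
most $Ci^2$ from every starting point. By the Markov property, its $L^8$ norm is at most $Ci^2$.
Summing over the periods between discoveries of new vertices, we get
$(\bE n_*^4)^{1/4}\le\sum_iCi^2\,\bP(R_*\ge i)^{1/8}\le C$.
\end{proof}

\begin{lemma}\label{lem:log}
Each $F(b,S)$ and each $W(y,S)$ is a finite sum of smooth positive functions $g$ of $\lambda$ with
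\[
|(\log g)'|\le CR^2,\qquad|(\log g)''|\le CR^3 .
\]
\end{lemma}

\begin{proof}
Along a path, record the set of visited vertices and the set of levels from which a descent has
been made. This record changes at most $2R$ times. Its final value and the last step determine
whether the path is counted. Fix the steps at which the record changes, and the last step. Sum
over the portions in between. The result is a product of at most $CR$ factors. Each factor is a
one-step probability, or a Green function of a killed chain on at most $R$ vertices.

By the all-minors matrix-tree theorem \cite{Ch}, such a Green function is $Z(\cdot)$ times a ratio
of two sums over forests. Each sum is a Laurent polynomial in $\beta$ with nonnegative
coefficients and exponents in $[-R,R]$. The first two derivatives of the logarithm of such a
polynomial are the mean and the variance of a distribution on $[-R,R]$. They are therefore
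bounded by $R$ and $R^2$.
\end{proof}

The next lemma is the key estimate. It says that trapping is negligible compared with $z$, except
in the long dead ends.

\begin{lemma}\label{lem:key}
For $\lambda_0\le\lambda<\lc$ and any constant $C_1$,
\begin{align}
\bE\sum_{b,S}R^3F&\le C\eps^{1/2}z,\label{eq:k1}\\
\bE\sum_{y,S,b}R^3\one\{\eta\le C_1R^2\}\,\beta^\eta W&\le C(1+C_1)\eps^{1/2}z,\label{eq:k2}\\
\bE\sum_{y,S,b}(R^2+\eta)\,\beta^\eta W&\le C\eps^{1/2}z\Delta^{-2},\qquad
\bE\sum_{y,S,b}\beta^\eta W\le C\eps^{1/2}z\Delta^{-1}.\label{eq:k3}
\end{align}
\end{lemma}

\begin{proof}
\emph{Classes of paths.} We treat types II and III together. In type II put $\omega^\circ=\omega$.
In type III, let $\omega^\circ$ be $\omega$ with the root edge closed, and redefine $x=y$ and
$t=\ell(y)$. Let $\Gamma$ now be the $\omega^\circ$-cluster of $y$ in $\HH_{j+1}$, empty if
$j=t$. Without its loops at $y$, the outer path is a path of the half-space walk in
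$\omega^\circ$.

Let $h$ be the highest level of $S\cup\Gamma$. Let $h'$ be the maximum of $j$ and the levels of
$S\setminus\Gamma$. Let $\rho$ be the power of $2$ with $\rho/2<R\le\rho$, and put
$\Lambda=\Lambda_{h,\rho}$, which contains $S$. A \emph{class} is a choice of $x,j,h,h',\rho$
and, in type II, of $b$. Of the conditions on $\omega^\circ$ and the path we keep only the
following.
\begin{itemize}
\item[(i)] An open path in $\HH_j$ leads from $x$ out of $\Lambda$.
\item[(ii)] $\Gamma$ is finite and meets all levels in $(j,t]$. Each of these levels contains at
least two vertices of $S\cup\Gamma$.
\item[(iii)] The path ends at $x$ in type III, and by crossing $b$ in type II. It has descents
from the levels $1,\dots,j$, and it has the given values of $h,h',\rho$. In type II it visits a
trapped vertex.
\end{itemize}
In type III we have $h=t$. These conditions then involve neither the root edge nor $\HH_{t+1}$,
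so they are independent of the dead end.

Let $\Pi$ be $\beta^{2(t-j)}$ times the annealed probability that the walk in $\omega^\circ$
satisfies (i)--(iii) at some time. From the first such time on, (E1) and (E2) bound the expected
number of further crossings of $b$, or visits to $y$, before leaving $\Lambda$. So a class of
type II contributes at most $C|\Lambda|\Pi$ to $\bE\sum F$. In type III, each visit to $y$ in
$\omega^\circ$ produces on average $\beta/(Z(y)-\beta)$ entries into the dead end. So a class of
type III contributes at most $\beta|\Lambda|\Pi$ to $\bE\sum W$, multiplied by the independent
expectation over the dead end.

\smallskip
\emph{First bound.} If $h'>j$, the path visits a vertex $x'\notin\Gamma$ on level $h'$. It must
return to level $j$ afterwards, since $\Gamma$ can only be entered from there, and since $t=j$
if $\Gamma$ is empty. So it has descents from all levels up to $h'$. Closing the root edge costs
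a factor $\eps$. Lemma \ref{lem:H} and \eqref{eq:range} therefore give
\begin{equation}\label{eq:first}
\Pi\le\eps^{-1}\beta^{2(t-j)}\min\big\{\kappa^{h'},\ 2e^{-\rho4^{-h-1}}\big\}.
\end{equation}

\emph{Second bound.} We claim that
\begin{equation}\label{eq:second}
\Pi\le C^{h+1}|\Lambda|^3\times
\begin{cases}
z^{h-j}&\text{in type III},\\
\eps z^{h-j}&\text{in type II with }j<t,\\
\eps z&\text{in type II with }j=t.
\end{cases}
\end{equation}
In the last case, some vertex of $\Lambda$ is trapped. This has probability at most
$C|\Lambda|\eps^{2d-1}\le C|\Lambda|\eps z$. In type III with $j=t$ there is nothing to prove.

So let $j<t$. If $h'=j$, put $i=j$. Otherwise fix $x'\in\Lambda$ as above. Let $i$ be the largest
level in $(j,h']$ such that an open path in $\HH_i$ leads from $x'$ out of $\Lambda$, with $i=j$
if there is none. By \eqref{eq:desc}, the quenched probability of returning from $x'$ to level
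$j$ inside $\Lambda$ is at most $|\Lambda|^2z^{i-j}$. If $i<h'$, the cluster $\Gamma'$ of $x'$ in
$\HH_{i+1}$ is finite, is disjoint from $\Gamma$, and meets all levels in $(i,h']$. Otherwise put
$\Gamma'=\varnothing$.

We apply the Peierls bound to $\Gamma$ and $\Gamma'$, and collect the factors level by level,
using \eqref{eq:scales}.
\begin{itemize}
\item A level in $(j,t]$ that is at most $i$ contributes $\beta^2(C\eps)^{2d-2}z\le Cz$.
\item A level in $(j,t]$ above $i$ contains two vertices of $\Gamma\cup\Gamma'$. Up to $h'$ this
is because both clusters meet it, and above $h'$ it follows from (ii). It contributes
$\beta^2(C\eps)^{4d-6}\le Cz$.
\item A level in $(t,h]$ is either at most $i$, or is met by $\Gamma\cup\Gamma'$. It contributes
$z$ or $(C\eps)^{2d-2}$, in both cases at most $Cz$.
\end{itemize}
In type II, the wall of $\Gamma$ also contains a closed vertical edge, which gives the factor
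$\eps$. Summing over $x'$ and $i$ proves \eqref{eq:second}.

\smallskip
\emph{Summation.} Put $\theta=1/(12d)$ and $\kappa_1=\max\{\kappa^\theta,z^{1/2}\}$. Take the
geometric mean of \eqref{eq:second} and the two bounds in \eqref{eq:first}, with weights
$1-2\theta,\theta,\theta$. We use that $t\le h$, that $h'\ge j$, and that $h'=h$ if $j=t$. We
also use $\eps^{-4\theta}z^{-6\theta}\le C\eps^{-1/2}$, which follows from \eqref{eq:scales}.
The result is
\[
\Pi\le C^{h+1}|\Lambda|^3\kappa_1^{(h-1)_+}e^{-\theta\rho4^{-h-1}}\times
\begin{cases}
\eps^{1/2}z&\text{in type II},\\
\eps^{-1/2}&\text{in type III}.
\end{cases}
\]
For given $h$ and $\rho$ there are at most $C(h+1)^2|\Lambda|$ classes. Moreover,
\[
\sum_\rho\rho^5|\Lambda_{h,\rho}|^5e^{-\theta\rho4^{-h-1}}\le C^{h+1}.
\]
If $\kappa$ is small, the sum over $h$ converges. Hence the sum of $\rho^5|\Lambda|\Pi$ over all
classes is at most $C\eps^{1/2}z$ in type II, and at most $C\eps^{-1/2}$ in type III. The first
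bound is \eqref{eq:k1}. Multiply the second by $\beta$ and by the bounds of Lemma
\ref{lem:dead}. Since $\beta\eps^{2d-3/2}\le2\eps^{1/2}z$, this gives \eqref{eq:k2} and
\eqref{eq:k3}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:large}}

Consider the event that $0$ lies in an infinite open cluster of the hyperplane $\{\ell=0\}$. As
$d\ge3$, its probability tends to $1$ as $p\to1$. It is independent of the dead end at $0$. Keep
in \eqref{eq:T} only the term with $y=0$ and empty outer path. This gives $T\ge\Theta/2$ for all
$\lambda\ge\lambda_0$. In the other direction, Lemmas \ref{lem:typeI} and \ref{lem:key} give
$T\le C/\Delta$ on $[\lambda_0,\lc)$. Together with Lemma \ref{lem:dead}, this proves (a) and (b).

By \eqref{eq:T} and Lemma \ref{lem:log}, $T$ is an integral of smooth positive functions $f$ of
$\lambda$, with respect to a measure that does not depend on $\lambda$. We bound $f'$ from above
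and $f''$ from below.

\emph{Type I.} Here $f=P_\omega(\gamma)$ is a product of $n=n(\gamma)$ factors $\beta^a/Z(x)$,
with $a\in\{1,0,-1\}$. At every vertex, the largest available exponent $a$ is chosen with
probability at least $1-Cz$. So the logarithm of each factor has first derivative at most $Cz$
and second derivative at least $-Cz$. Hence
\[
f'\le Cnzf,\qquad f''\ge f\,(\log f)''\ge-Cnzf .
\]
We can do better for one family of paths. With probability at least $1/2$, the edge above $0$ is
open and $0$ lies in an infinite cluster of $\{\ell=0\}$. On this event, a single horizontal step
is a path of type I. For it $f=1/Z(0)=1/(\beta+k+z)$ with $k\le2d-2$, so that $f'\le-z/2$ and
$f''\ge z/2$. By Lemma \ref{Lem:typeIref}%
\makeatletter\@ifundefined{r@Lem:typeIref}{\global\@namedef{r@Lem:typeIref}{{6.4}{}}}{}\makeatother,
for $\kappa$ small, the upper bounds for $f'$ in type I integrate to at most $-z/8$. The lower
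bounds for $f''$ integrate to at least $z/8$.

\emph{Types II and III.} Here $f$ is a multiple of $\beta^\eta g$, with $g$ as in Lemma
\ref{lem:log} and $\eta=0$ in type II. Thus $f'\le(CR^2+\eta)f$. For a suitable $C_1$,
\[
f''=f\big[(\eta+(\log g)')^2+(\log g)''\big]\ge-CR^3\,\one\{\eta\le C_1R^2\}\,f .
\]
By Lemma \ref{lem:key}, these bounds integrate to at most $C\eps^{1/2}z\Delta^{-2}$ and at least
$-C\eps^{1/2}z$, respectively.

Altogether, the lower bounds for $f''$ integrate to at least $z/8-C\eps^{1/2}z>0$. The upper
bounds for $f'$ integrate to at most $-z/8+C\eps^{1/2}z\Delta^{-2}$, which is negative when
$\Delta\ge C\eps^{1/4}$ with a larger $C$. All these bounds are absolutely integrable, locally
uniformly in $\lambda<\lc$. Write first and second divided differences of $f$ as averages of $f'$
and $f''$, and apply Fubini's theorem. This proves (c) and (d). \qed

\section{The proof of unimodality}\label{sec:proof}

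\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:crit}]
Take $\lambda_0$ from Proposition \ref{prop:large}. Apply Proposition \ref{prop:small} with
$\lambda_+=\lambda_0+1$ and $\delta=\frac12\min_{[0,\lambda_+]}v_0'$. Let $p$ be close enough to
$1$ for both propositions to hold, with $\lc>\lambda_++1$.

Then $v$ is continuous and strictly increasing on $[0,\lambda_+]$. On $[\lambda_0,\lc)$, the
function $T=1/v$ is finite and strictly convex. It decreases on $[\lambda_0,\lambda_+]$ and tends
to infinity at $\lc$. So it has a unique minimiser $\lambda_*\in[\lambda_+,\lc)$. It is strictly
decreasing before $\lambda_*$ and strictly increasing after. Convexity gives the continuity of
$v$ on $(\lambda_0,\lc)$. Parts (a) and (b) of Proposition \ref{prop:large} give continuity at
$\lc$, linear vanishing there, and $v=0$ on $[\lc,\infty)$. Part (d) gives
$\lambda_*\ge\lc-C\eps^{1/4}$. The asymptotics of $\lc$ are part of the same proposition.
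\end{proof}

\end{document}
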